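# The exact lifespan for the critical Strauss equation on Kerr and Minkowski spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $-\Box_g u=|u|^p$ at the critical power $p=1+\sqrt2$, with data of size $\varepsilon$, on the exterior of a Kerr black hole with $|a|<M$ or on Minkowski space. We prove that $\varepsilon^{p(p-1)}\log T_\varepsilon$ converges as $\varepsilon\to0$, where $T_\varepsilon$ is the lifespan. The limit is the blow-up time of an explicit nonlocal equation on the sphere, whose initial value is determined by the radiation field of the linear solution. No sign or symmetry condition is imposed on the data.

## 1. Introduction

Throughout, $p=1+\sqrt2$ and $q=1/p'=1-1/p$, so that
$$p-2=1/p,\qquad 3-p=q,\qquad pq=p-1=2-q. \tag{1}$$

### Setting

Let $g$ be the Kerr metric with $|a|<M$, of signature $(-+++)$, with Boyer–Lindquist coordinates $(\bar t,r,\theta,\bar\phi)$. Put
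$$\Delta=r^2-2Mr+a^2,\qquad \rho^2=r^2+a^2\cos^2\theta,\qquad \varpi^2=r^2+a^2.$$
Let $r_+$ be the larger root of $\Delta$, let $dr_*/dr=\varpi^2/\Delta$, and let $w=\bar t-r_*$ be the retarded time.

We use Kerr-star coordinates $t=\bar t+h(r)$, $\phi=\bar\phi+\tilde h(r)$ as in [2]. Here $h$ and $\tilde h$ vanish for large $r$, and $h-r_*$ is smooth at $r_+$. The metric is smooth up to the future event horizon, and the slices of constant $t$ are spacelike. We identify them with $\Sigma=\{x=r\omega\in\mathbb R^3:r\ge r_+\}$ and denote their future unit normal by $\mathbf n$. We also allow Minkowski space, where $M=a=0$, $t=\bar t$ and $\Sigma=\mathbb R^3$.

Fix real $f_0,f_1\in C_c^\infty(\Sigma)$, whose supports may meet the horizon, and consider
$$-\Box_g u=|u|^p,\qquad (u,\mathbf nu)|_{t=0}=\varepsilon(f_0,f_1). \tag{2}$$
Since $p>2$, the usual iteration gives a unique maximal solution
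$$u\in C([0,T_\varepsilon);H^3)\cap C^1([0,T_\varepsilon);H^2).$$
Its norm is unbounded if $T_\varepsilon<\infty$.

### Previous results

* **Minkowski space.** John [5] showed that $1+\sqrt2$ is the critical power, and Schaeffer [12] proved blow-up at this power. Zhou [15] proved $c\le\varepsilon^{p(p-1)}\log T_\varepsilon\le C$.
* **Black holes, existence.** Lindblad, Metcalfe, Sogge, Tohaneanu and Wang [8] proved global existence for supercritical powers when $|a|\ll M$. At the critical power, the best lower bound is $\log T_\varepsilon\ge c\varepsilon^{-2\sqrt2}$. It is due to Wang [13] for $a=0$ and to Dai, Fang and Wang [3] for $|a|\ll M$.
* **Black holes, blow-up.** For $a=0$ and nonnegative data, Lai and Zhou [7] proved $\log T_\varepsilon\le C\varepsilon^{-(2+\sqrt2)}$ and left its optimality open. For $a\ne0$, Liu and Wang [9] proved blow-up for subcritical powers and suitable data.

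To my knowledge, three questions have remained open at the critical power: blow-up for any $a\neq0$, the order of $\log T_\varepsilon$ on any black hole, and the limit of $\varepsilon^{p(p-1)}\log T_\varepsilon$, even in Minkowski space. We settle all three.

### The result

Let $\psi$ solve $\Box_g\psi=0$ with data $(f_0,f_1)$. Its radiation field is $\mathcal F(w,\omega)=\lim_{r\to\infty}r\psi$, with the limit taken at fixed $(w,\omega)$. Define
$$A_0(\omega)=\int_{\mathbb R}|\mathcal F(w,\omega)|^p\,dw,\qquad KA(\omega)=\frac1{4\pi}\int_{\mathbb S^2}\frac{A(\omega')\,d\omega'}{(1-\omega\cdot\omega')^{q}}.$$
Let $s_*\in(0,\infty]$ be the maximal existence time of the following ordinary differential equation in $C(\mathbb S^2)$:
$$\partial_sA=|KA|^p,\qquad A(0)=A_0. \tag{3}$$
A bar over a function on $\mathbb S^2$ denotes its mean.

**Theorem.** *On every Kerr exterior with $|a|<M$, and on Minkowski space,*
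$$\lim_{\varepsilon\to0^+}\varepsilon^{2+\sqrt2}\log T_\varepsilon=s_*.$$
*The limit is finite if and only if $\mathcal F\not\equiv0$. In that case*
$$c_*(\max A_0)^{1-p}\le s_*\le c_*(\bar A_0)^{1-p},\qquad c_*=\frac{2^{p-1}}{(p-1)p^p}. \tag{4}$$
*The data with $\mathcal F\equiv0$ form a proper linear subspace. Indeed, $\mathcal F\not\equiv0$ whenever $f_0=0$ and $0\le f_1\not\equiv0$.*

For radial data on Schwarzschild or Minkowski space, the limit is therefore $c_*(\int|\mathcal F|^pdw)^{1-p}$. The theorem is an analogue of the John–Hörmander lifespan formula for quasilinear equations.

### Method

The blow-up argument uses the key idea of Lai and Tu [6], who studied waves with space-dependent damping, building on Ikeda, Sobajima and Wakasa [4]. One constructs positive separated solutions $\Phi_\lambda$ of the adjoint equation, uniformly for small $\lambda$, and tests against a cutoff of $\int\Phi_\lambda\lambda^{q-1}d\lambda$. We construct such solutions on Kerr and insert an arbitrary weight $\beta(\lambda)$ in the superposition. Duality in $\beta$ then gives an inequality strong enough to locate the blow-up time.

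The existence argument uses the near/far decomposition and duality of [8, 13], with a new $\ell^p$ summation over dyadic shells and an explicit approximate solution. A Harnack inequality for (3) joins the two arguments. It is proved by the reflection method that Ye [14] used for the Yamabe flow.

## 2. Preliminaries

Rescaling $u$ to $c^{2/(p-1)}u(ct,cx)$ changes $\mathcal F$ to $c^{1/p}\mathcal F(cw,\omega)$ and preserves $A_0$. So on Kerr we assume $r_+=1$.

The function $w-M^2/r$ increases along future causal curves in the exterior. Indeed, $\rho^2$ times the squared length of its gradient is
$$a^2\sin^2\theta-2\varpi^2M^2r^{-2}+\Delta M^4r^{-4}<0\qquad(M>0).$$
Since $w$ is bounded below on the support of the data, we can fix the additive constant in $r_*$ so that
$$w\ge1,\quad\text{and hence}\quad r\le t+C,\quad\text{on the supports of }u\text{ and }\psi. \tag{5}$$
The volume form is $dV=\rho^2\,dt\,dr\,d\omega\approx dt\,dx$.

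### Norms

Write $\nabla=\nabla_x$, $\partial=(\partial_t,\nabla)$, $\Omega=x\wedge\nabla$ and $Y=(\nabla,\Omega)$. Let
$$Q_1=\{r<2\},\qquad Q_n=\{n\le r<n+1\}\quad(n\ge2).$$
These sets are intersected with $\Sigma$ for functions defined only there. For $j\ge0$, write $n\sim j$ if $2^j\le n<2^{j+1}$, and let $D_j=\bigcup_{n\sim j}Q_n$.

Space-time norms are taken over $0\le t\le T$, and constants never depend on $T$. Define
$$\|z\|_{X_j}^p=2^{-j}\sum_{n\sim j}\int_0^T\|z\|_{L^2(Q_n)}^p\,dt,\qquad \Gamma_j(G)=2^{j/p}\sum_{n\sim j}\int_0^T\|G\|_{L^2(Q_n)}\,dt.$$
Define $X_j^\infty$ like $X_j$, with $n\|z\|_{L^\infty(Q_n)}$ in place of $\|z\|_{L^2(Q_n)}$. The suprema over $j$ are denoted by $\|z\|_X$, $\|z\|_{X^\infty}$ and $\Gamma_*(G)$. Note that $\|G\|_{L^1L^2}\lesssim\Gamma_*(G)$.

Hölder's inequality and $p-2=1/p$ give
$$\Gamma_j(|z_1|^{p-1}z_2)\lesssim\|z_1\|_{X_j^\infty}^{p-1}\|z_2\|_{X_j}. \tag{6}$$
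On $[n,n+1]\times\mathbb S^2$, and on $Q_1$, we have $H^2\subset C^{1/2}$ and $\|Yz\|_{L^4}^2\lesssim\|z\|_{L^\infty}\|Y^{\le2}z\|_{L^2}$, uniformly in $n$. Hence
$$\|z\|_{X_j^\infty}\lesssim\|Y^{\le2}z\|_{X_j},\qquad \Gamma_j(Y^{\le2}|z|^p)\lesssim\|z\|_{X_j^\infty}^{p-1}\|Y^{\le2}z\|_{X_j}. \tag{7}$$

We also use the local energy norms
$$\|z\|_{LE}=\sup_j2^{-j/2}\|z\|_{L^2([0,T]\times D_j)},\qquad \|G\|_{LE^*}=\sum_j2^{j/2}\|G\|_{L^2([0,T]\times D_j)},$$
and we set $E=L^\infty L^2\cap LE$ and $E^*=L^1L^2+LE^*$.

### Quoted results

We use three linear results. The first two are classical in Minkowski space.

**(L1)** ([2, Theorems 3.1 and 3.2] and Duhamel's formula.) There is $R_0$ such that, for all $m\ge0$ and $R>R_0$, solutions of $-\Box_gu=F$ with bounded spatial support satisfy
$$\|\partial u\|_{L^\infty H^m}+\|\nabla^{\le m}u\|_{L^2_{t,x}(r\le R)}+\|\nabla^{\le m}\partial u\|_{L^2_{t,x}(R_0\le r\le R)}\lesssim_{m,R}\|\partial u(0)\|_{H^m}+\|F\|_{L^1H^m}.$$

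**(L2)** ([2, Corollary 3.1], [11].) The radiation field $\mathcal F$ exists, and $|r\psi|\lesssim\langle w\rangle^{-1/2}$ for $r\ge R_0$.

Since $p>2$, dominated convergence then gives
$$\int_0^\infty|r\psi(t,r\omega)|^p\,dt\longrightarrow A_0(\omega)\qquad(r\to\infty), \tag{8}$$
boundedly and pointwise, hence in $L^2(\mathbb S^2)$.

**(L3)** ([10]; see [8, Lemma 3.3].) On $\mathbb R^{1+3}$, let $L_0=\partial_t^2-\Delta_x$ and $L=L_0-\partial_\alpha\gamma^{\alpha\beta}\partial_\beta$. Suppose that $\gamma$ is smooth and symmetric, and that $|\gamma|+\langle x\rangle|\partial\gamma|\le c\langle x\rangle^{-1/2}$ with $c$ small. Then the forward solution operator $\mathcal G$ of $L$, with zero data, satisfies
$$\|\partial\mathcal GG\|_E+\|\langle x\rangle^{-1}\mathcal GG\|_E\lesssim\|G\|_{E^*}. \tag{9}$$

As in [8], applying (9) backwards in time and using the formal self-adjointness of $L$ gives
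$$\|\mathcal GG\|_E\lesssim\min\big(\|G\|_{L^1\dot H^{-1}},\ \|\langle x\rangle G\|_{LE^*}\big). \tag{10}$$
We write $\mathcal G_0$ for the solution operator of $L_0$.

### The operator near infinity

Let $\kappa=-1/g^{tt}=1+O(1/r)$. We take $\gamma$ to be $\kappa g^{-1}$ minus the inverse Minkowski metric, cut off radially to a region so distant that (L3) applies. For large $r$, the difference $-\kappa\Box_g-L$ is a vector field whose coefficients are symbols of order $-2$.

The tensor $\gamma$ is independent of $t$. It is the sum of a rotation-invariant symbol of order $-1$ (the Schwarzschild part) and a symbol of order $-2$. Moreover $\gamma^{00}=0$. Also $\partial_i\gamma^{0i}=0$, because $\gamma^{0i}\partial_i$ is an axisymmetric multiple of $\partial_\phi$. Therefore
$$|(L-L_0)z|\lesssim\langle x\rangle^{-1}|\partial\nabla z|+\langle x\rangle^{-2}|\nabla z|,\qquad |[L,Y^\alpha]z|\lesssim\langle x\rangle^{-2}|\partial Y^{\le|\alpha|}z|. \tag{11}$$

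## 3. Linear estimates

**Lemma 1.** *Write $\Gamma_j=\Gamma_j(G)$ and $\Gamma_*=\Gamma_*(G)$.*

*(a) We have*
$$\|\mathcal GG\|_{X_k}\lesssim\Big(\sum_{j<k}\Gamma_j^p\Big)^{1/p}+\Gamma_*.$$
*In particular $\|\mathcal GG\|_X\lesssim\|\Gamma_j\|_{\ell^p}$. The same bounds hold for $\mathcal G_0$.*

*(b) $\|\mathcal GG\|_X\lesssim\|\langle x\rangle^2G\|_{LE}$.*

*(c) $\|(\mathcal G-\mathcal G_0)G\|_X\lesssim\Gamma_*\log\log(T+20)$.*

*(d) Let $0<\delta<1/2$. Suppose that $G$ is supported in $\{|t-r|\le\delta r,\ \delta^{-1}\le r\le T/2\}$ and that $\int G(t,x)\,dt=0$ for every $x$. Then*
$$\|\mathcal G_0G\|_X\lesssim\delta^{1/p}\|\Gamma_j\|_{\ell^p}.$$

**Proof.** Integrating radially from infinity gives
$$\|f\|_{L^2(Q_n)}\lesssim\min\big(\|f\|_2^{1/2}\|\nabla f\|_2^{1/2},\ n^{1/2}\|\nabla f\|_2\big). \tag{12}$$
Fix $k$. Regard $z^\sharp(t,n)=\|z(t)\|_{L^2(Q_n)}$ as a function on $[0,T]\times\{n\sim k\}$, with $2^{-k}dt$ times counting measure. Then $\|z^\sharp\|_p=\|z\|_{X_k}$ and $\|z^\sharp\|_2\le\|z\|_E$. Bounding $\|z^\sharp\|_\infty$ by (12), we get
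$$\|z\|_X\lesssim\|z\|_E^{1/2+1/p}\|\nabla z\|_E^{1/2-1/p}. \tag{13}$$

(a) Let $P_N$, $N\in2^{\mathbb Z}$, be spatial Littlewood–Paley projections. By (12) and Bernstein's inequality,
$$\|P_Nf\|_{L^2(Q_n)}\lesssim N^{1/2}\min(1,nN)\|f\|_2.$$
By duality, $\|P_NG\|_{L^1L^2}\lesssim N^{1/2+1/p}c_N$, where
$$c_N=\sum_{j\ge0}b(2^jN)\Gamma_j,\qquad b(\xi)=\min(\xi^{-1/p},\xi^q).$$
Note that $c_N\lesssim\min(1,N^{-1/p})\Gamma_*$.

For $z_N=\mathcal GP_NG$, estimates (9) and (10) give
$$N\|z_N\|_E+\|\nabla z_N\|_E\lesssim N^{1/2+1/p}c_N. \tag{14}$$
Thus $\|z_N^\sharp\|_2\lesssim N^{1/p-1/2}c_N$ and $\|z_N^\sharp\|_\infty\lesssim N^{1/p}c_N$. We apply the discrete $J$-method for $(L^2,L^\infty)_{1-2/p,p}=L^p$ (see [1]), with parameters $N^{-1/2}$. For any set $\mathcal I$ of frequencies it yields
$$\Big\|\sum_{N\in\mathcal I}z_N\Big\|_{X_k}\lesssim\|c_N\|_{\ell^p(\mathcal I)}. \tag{15}$$

Take $\mathcal I=\{N>2^{-k}\}$. By Young's inequality, the terms of $c_N$ with $j<k$ contribute at most $C(\sum_{j<k}\Gamma_j^p)^{1/p}$. The terms with $j\ge k$ sum to at most $C(2^kN)^{-1/p}\Gamma_*$, so they contribute $O(\Gamma_*)$.

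For $N\le2^{-k}$, the second bound in (12) gives $\|z_N\|_{X_k}\lesssim(2^kN)^{1/2-1/p}c_N$. These terms also sum to $O(\Gamma_*)$.

(b) Normalize the right side to be $1$, and put $G_j=1_{D_j}G$. By (9) and (10), $\|\nabla\mathcal GG_j\|_E\lesssim2^{-j}$ and $\|\mathcal GG_j\|_E\lesssim1$. Apply (13) and sum over $j$.

(c) We have $(\mathcal G-\mathcal G_0)P_NG=\mathcal GF_N$, where $F_N=(L_0-L)\mathcal G_0P_NG$. Since $\nabla$ commutes with $\mathcal G_0$, (9) and (11) give
$$\|\langle x\rangle F_N\|_E\lesssim N\|P_NG\|_{L^1L^2}.$$
Using $LE^*$ on $r\le T$ and $L^1L^2$ on $r>T$, we get $\|F_N\|_{E^*}\lesssim\log(T+2)\|\langle x\rangle F_N\|_E$. Combine this with (9) and (13), and with (14) for both $\mathcal G$ and $\mathcal G_0$. The result is
$$\|\mathcal GF_N\|_X\lesssim\min\big(1,N\log(T+2)\big)^{1/2-1/p}\min(1,N^{-1/p})\,\Gamma_*.$$
Summing over $N$ proves (c).

(d) The function $\tilde G=\int_0^tG$ is supported in the same region, so $\Gamma_j(\tilde G)\lesssim\delta2^j\Gamma_j$. Also
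$$\mathcal G_0P_N(1_{D_j}G)=\partial_t\mathcal G_0P_N(1_{D_j}\tilde G).$$
Apply (9) to the right side and to its gradient, and take the better of the two available bounds on each shell. This gives (14) for $\mathcal G_0$, with $b(\xi)$ replaced by $\min(1,\delta\xi)b(\xi)$. The sum of this kernel over dyadic $\xi$ is $O(\delta^{1/p})$. Now use (15) and Young's inequality. ∎

Sources defined on $\Sigma$ are extended by zero when $\mathcal G$ or $\mathcal G_0$ is applied.

**Proposition 2.** *Let $m\in\{2,3\}$. Suppose that $u\in CH^{m+1}\cap C^1H^m$ has bounded support in $[0,T]\times\Sigma$ and solves $-\Box_gu=F$ with data $\varepsilon(f_0,f_1)$. Put $\Gamma_j=\Gamma_j(Y^{\le m}F)$ and $\Gamma_*=\sup_j\Gamma_j$. Then*
$$\|\partial u\|_{L^\infty H^m}+\|Y^{\le m}u\|_{X_k}\lesssim\varepsilon+\Gamma_*+\Big(\sum_{j<k}\Gamma_j^p\Big)^{1/p}, \tag{16}$$
$$\|u-\varepsilon\psi-\mathcal G_0F\|_X\lesssim\Gamma_*\log\log(T+20). \tag{17}$$

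**Proof.** Put $\mathcal N=\varepsilon+\Gamma_*$, so that $\|Y^{\le m}F\|_{L^1L^2}\lesssim\mathcal N$. Let $\chi(r)$ vanish for $r\le R$ and equal $1$ for $r\ge R+1$, with $R$ large.

The energy bound follows from (L1). By (L1) and Hardy's inequality, $Y^{\le m}((1-\chi)u)$ is $O_R(\mathcal N)$ in $L^2L^2\cap L^\infty L^2$, and hence in $X$.

For large $R$, the function $z=\chi u$ has zero data. For $|\alpha|\le m$, (11) gives
$$LY^\alpha z=Y^\alpha(\chi\kappa F)+G_\alpha,$$
$$|G_\alpha|\le Cr^{-2}|\partial Y^{\le m}z|+C_R1_{\{R\le r\le R+1\}}|\nabla^{\le m}\partial^{\le1}u|,$$
with $C$ independent of $R$. By (9) and (L1),
$$\|\partial Y^{\le m}z\|_E\le C_R\mathcal N+CR^{-1}\|\partial Y^{\le m}z\|_E.$$
Fix $R$ so large that the last term can be absorbed. Then $\|\langle x\rangle^2G_\alpha\|_{LE}\lesssim\mathcal N$, and Lemma 1(a),(b) gives (16).

Applied to $u-\varepsilon\psi$, which has zero data, the same argument shows that
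$$\|u-\varepsilon\psi-\mathcal G(\chi\kappa F)\|_X\lesssim\Gamma_*.$$
Since $\Gamma_j((\chi\kappa-1)F)\lesssim2^{-j}\Gamma_*$, Lemma 1(a),(c) gives (17). ∎

Taking $m=3$ and $F=0$, and using (7), we obtain
$$\|\psi\|_{X^\infty}+\|\Omega\psi\|_{X^\infty}\lesssim1. \tag{18}$$
Consequently
$$2^{-j}\int_{2^j}^{2^{j+1}}\!\!\int_0^\infty|r\psi(t,r\omega)-r\psi(t,r\omega')|^p\,dt\,dr\lesssim|\omega-\omega'|^p.$$
Letting $j\to\infty$ shows that $\omega\mapsto\mathcal F(\cdot,\omega)\in L^p(\mathbb R)$ is Lipschitz. Hence $A_0$ is Lipschitz.

## 4. The equation on the sphere

If $\mathcal F\equiv0$, then $A\equiv0$ and $s_*=\infty$. In the remaining case we need to know that the blow-up of $A$ is detected by its mean.

**Lemma 3.** *If $\mathcal F\not\equiv0$, then (4) holds and $\int_0^{s_*}\bar A(s)^p\,ds=\infty$.*

**Proof.** The kernel of $K$ is positive and symmetric, and $K1=p2^{-q}$. Thus $(K1)^p=p^p2^{1-p}$. Comparison with solutions independent of $\omega$ gives the lower bound in (4). Jensen's inequality gives $\bar A'\ge p^p2^{1-p}\bar A^p$, which implies the upper bound.

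Fix $s_1\in(0,s_*)$. Then $A(s_1)>0$ everywhere. The flow of (3) commutes with rotations and depends in a locally Lipschitz way on the data in $C(\mathbb S^2)$. So $\log A(s_1)$ is Lipschitz, say with constant $C_1$ for the chordal distance.

Let $\omega(\xi)$, $\xi\in\mathbb R^2$, be inverse stereographic projection from any pole, and put $\nu(\xi)=2/(1+|\xi|^2)$. Then
$$|\omega(\xi)-\omega(\xi')|^2=\nu(\xi)\nu(\xi')|\xi-\xi'|^2,\qquad d\omega=\nu^2d\xi.$$
Because $pq=p-1=2-q$, the function $\tilde A=\nu^{p-1}A$ satisfies
$$\partial_s\tilde A=c\big(|\cdot|^{-2q}*\tilde A\big)^p$$
for a constant $c>0$.

For a unit vector $e$ and $\ell>0$, let $\Pi=\{\xi\cdot e<\ell\}$, and let $\xi^*$ be the reflection of $\xi$ in $\partial\Pi$. For $\xi\in\Pi$,
$$\zeta:=\frac{\nu(\xi)}{\nu(\xi^*)}=1+\ell\,\nu(\xi)|\xi-\xi^*|,\qquad |\omega(\xi)-\omega(\xi^*)|\le\min\Big(2,\frac{\zeta-1}\ell\Big).$$
Choose $\ell$ with $(p-1)\log(1+2\ell)\ge2C_1$. By concavity,
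$$C_1\min\big(2,(\zeta-1)/\ell\big)\le(p-1)\log\zeta\qquad(\zeta\ge1).$$
Therefore
$$\tilde A(s,\xi)\ge\tilde A(s,\xi^*)\qquad(\xi\in\Pi) \tag{19}$$
holds at $s=s_1$, for every pole and every $e$.

Convolution with $|\cdot|^{-2q}$ preserves this property. Indeed, the values of $|\cdot|^{-2q}*f$ at $\xi$ and $\xi^*$ differ by
$$\int_\Pi\big(|\xi-\xi'|^{-2q}-|\xi^*-\xi'|^{-2q}\big)\big(f(\xi')-f(\xi'^*)\big)\,d\xi'.$$
So all Picard iterates starting from $A(s_1)$ satisfy (19). They increase to $A$, and hence (19) holds on $[s_1,s_*)$.

Taking $\xi=0$ gives $A(s,\omega')\le(1+4\ell^2)^{p-1}A(s,\omega)$ whenever $\omega$ and $\omega'$ are at angular distance $2\arctan(2\ell)\in(0,\pi)$. Any two points of the sphere are joined by a bounded number of steps of this length. Thus $\max A(s)\le C\bar A(s)$ on $[s_1,s_*)$, and
$$\max A(s)\le\max A(s_1)+C\int_{s_1}^s\bar A^p.$$
The left side tends to infinity as $s\to s_*$. ∎

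## 5. Existence up to $s_*$

Fix $0<S<s_*$, put $\delta=\varepsilon^{p(p-1)}$, and let $T\le e^{S/\delta}$. In this section constants may depend on $S$. The notation $o(\cdot)$ refers to $\varepsilon\to0$, uniformly in $T$.

Define
$$G_A=r^{-p}A(\delta\log r,\omega)\,1_{\{r\ge2,\ 0\le t-r\le1\}},\qquad v=\mathcal G_0G_A.$$
Our approximate solution on $[0,T]\times\Sigma$ is
$$U=\varepsilon\psi+\varepsilon^pv=\varepsilon(\psi+\delta^{1/p}v).$$

In Kirchhoff's formula, write the source point as $\varrho\omega'$ and change variables from $\varrho$ to $\tau=t-\varrho-|x-\varrho\omega'|$. This gives
$$v(t,r\omega)=\frac1{4\pi}\int_0^1\!\!\int_{\mathbb S^2}\Big(\frac{t'^2-r^2}2\Big)^{-1/p}\frac{A(\delta\log\varrho,\omega')}{(t'-r\,\omega\cdot\omega')^q}\,d\omega'd\tau, \tag{20}$$
where
$$t'=t-\tau,\qquad \varrho=\frac{t'^2-r^2}{2(t'-r\,\omega\cdot\omega')},$$
and the integration is restricted to $t'>r$ and $\varrho\ge2$. On this set $\varrho\le t'$. Since $q<1$,
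$$0\le v\lesssim\langle t\rangle^{-1}\langle t-r\rangle^{-1/p}1_{\{t>r\}}. \tag{21}$$
Hence $\|v\|_{X^\infty}^p\lesssim1/\delta$, and by (18),
$$\|U\|_{X^\infty}\le C_S\varepsilon. \tag{22}$$

Call the shell $D_j$ *good* if $\delta^{-1/2}\le j\le\log_2T-2$. The set $\{r\le T+C\}$ meets $O(\delta^{-1})$ shells, of which $O(\delta^{-1/2})$ are not good.

**Lemma 4.** *Uniformly for $r$ in good shells,*
$$I(r\omega):=\int_{|t-r|\le\delta r}|U|^p\,dt=\varepsilon^pr^{-p}\big(A(\delta\log r,\omega)+o(1)\big), \tag{23}$$
*with the error measured in $L^2(\mathbb S^2)$. Moreover,*
$$\|\mathcal G_0|U|^p-\varepsilon^pv\|_X=o(\varepsilon). \tag{24}$$

**Proof.** Put $y=t-r$ and $W=\delta^{-2}$. In good shells,
$$|w-y|\lesssim\log r\lesssim\delta^{-1}\ll W\ll\delta r.$$
By (L2), (8) and (21),
$$\int_{|y|\ge W}|r\psi|^pdy\lesssim W^{1-p/2},\qquad \int_{|y|\le W}|r\psi|^pdy=A_0+o(1),\qquad \delta\int_{y\le W}|rv|^pdy\lesssim\delta\log W.$$
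So the range $y\le W$ contributes $A_0+o(1)$ to $\varepsilon^{-p}r^pI$. In the range $y\ge W$, the term $\psi$ can be dropped, by the triangle inequality in $L^p(dy)$.

Let $W\le y\le\delta r$. In (20) we then have
$$\tfrac12(t'^2-r^2)=ry(1+O(\delta)),\qquad 0\le\frac{t'-r\,\omega\cdot\omega'}r-(1-\omega\cdot\omega')\le\delta.$$
The cap $1-\omega\cdot\omega'\le\delta^{1/2}$ contributes $o(1)$ to $y^{1/p}rv$. Outside the cap, $y/3\le\varrho\le2\delta^{-1/2}y$, so $\delta\log\varrho=\delta\log y+o(1)$. Therefore, uniformly,
$$rv=y^{-1/p}\big(KA(\delta\log y,\omega)+o(1)\big).$$
By (3),
$$\delta\int_W^{\delta r}|rv|^pdy=\int_{\delta\log W}^{\delta\log(\delta r)}(KA)^p\,ds+o(1)=A(\delta\log r)-A_0+o(1).$$
This proves (23).

For (24), we estimate $\mathcal G_0(|U|^p-\varepsilon^pG_A)$, using $\varepsilon^p\delta^{-1/p}=\varepsilon$. By (6) and (22), the source has $\Gamma_j\lesssim\varepsilon^p$ on every shell. By Lemma 1(a), the shells that are not good contribute $O(\varepsilon^p\delta^{-1/(2p)})=o(\varepsilon)$.

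On the good shells, split the source into
$$\begin{aligned}
G^1&=|U|^p1_{\{|y|>\delta r\}},\\
G^2&=\big(I-\varepsilon^pr^{-p}A(\delta\log r,\omega)\big)1_{\{0\le y\le1\}},\\
G^3&=|U|^p1_{\{|y|\le\delta r\}}-I\,1_{\{0\le y\le1\}}.
\end{aligned}$$
By (L2) and (21),
$$\Gamma_j(G^1)\lesssim\varepsilon^p\big(W^{1-p/2}+\delta\log(1/\delta)\big)=o(\varepsilon^p).$$
By (23), $\Gamma_j(G^2)=o(\varepsilon^p)$. So both terms contribute $o(\varepsilon)$, by Lemma 1(a). Finally, $G^3$ satisfies the hypotheses of Lemma 1(d), with $\Gamma_j(G^3)\lesssim\varepsilon^p$. It contributes $O(\delta^{1/p}\varepsilon)$. ∎

**Proposition 5.** *For small $\varepsilon$ we have $T_\varepsilon>e^{S/\delta}$. On $[0,e^{S/\delta}]$,*
$$\|u\|_{X^\infty}\lesssim\varepsilon,\qquad \|u-U\|_X=o(\varepsilon).$$

**Proof.** Suppose that $T<T_\varepsilon$, $T\le e^{S/\delta}$ and
$$\|Y^{\le2}u\|_X\le B\varepsilon, \tag{25}$$
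where $B$ will be chosen below. By (7), $\|u\|_{X^\infty}\lesssim B\varepsilon$ and $\Gamma_*(Y^{\le2}|u|^p)\lesssim(B\varepsilon)^p$.

Put $d=u-U$. Since $\log\log(T+20)\lesssim\log(1/\varepsilon)$, (17) and (24) give
$$\|d-\mathcal G_0(|u|^p-|U|^p)\|_X=o(\varepsilon).$$
By (6) and Lemma 1(a),
$$\|d\|_{X_k}^p\le o(\varepsilon^p)+C_{B,S}\,\delta\sum_{j<k}\|d\|_{X_j}^p.$$
Only $k\lesssim1/\delta$ occur. The discrete Gronwall inequality therefore gives $\|d\|_X=o(\varepsilon)$ for each fixed $B$.

Next we bound $\|u\|_{X^\infty}$ independently of $B$. Compare $u$ with its averages over balls of radius $\vartheta\le1$ in $[n,n+1]\times\mathbb S^2$, or in $Q_1$. Since $H^2\subset C^{1/2}$,
$$\|u\|_{X^\infty}\le\|U\|_{X^\infty}+C\vartheta^{-3/2}\|d\|_X+C\vartheta^{1/2}\|Y^{\le2}u\|_X.$$
Choose $\vartheta$ small depending on $B$, and then $\varepsilon$ small. By (22), $\|u\|_{X^\infty}\le(C_S+1)\varepsilon$.

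Now (7) and (16) give, for $\varepsilon\le\varepsilon_0(B,S)$,
$$\|Y^{\le2}u\|_{X_k}^p\le C\varepsilon^p+C_S'\,\delta\sum_{j<k}\|Y^{\le2}u\|_{X_j}^p,$$
with constants independent of $B$. By Gronwall's inequality, $\|Y^{\le2}u\|_X\le B_S\varepsilon$, with $B_S$ independent of $B$.

Take $B=2B_S$. The left side of (25) is continuous in $T$ and vanishes at $T=0$. So (25) holds for all $T<T_\varepsilon$ with $T\le e^{S/\delta}$. By (16) with $k=0$, the $H^3\times H^2$ norm stays bounded on this interval. Hence $T_\varepsilon>e^{S/\delta}$. ∎

Since $S<s_*$ was arbitrary,
$$\liminf_{\varepsilon\to0}\delta\log T_\varepsilon\ge s_*. \tag{26}$$

## 6. Blow-up at $s_*$

### Positive solutions of the linear equation

In the coordinates $(w,r,\theta)$, the wave operator on axisymmetric functions is given by
$$\rho^2\Box_g=\partial_r\Delta\partial_r-2\varpi^2\partial_w\partial_r-2r\partial_w+a^2\sin^2\theta\,\partial_w^2+\Delta_{\mathbb S^2}. \tag{27}$$

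**Lemma 6.** *There is $\lambda_0\in(0,1)$ such that, for $0<\lambda\le\lambda_0$, the equation $\Box_g\Phi_\lambda=0$ has an axisymmetric solution in the open exterior satisfying, uniformly in $\lambda$,*
$$\Phi_\lambda\approx\frac{e^{-\lambda w}}{1+\lambda r},\qquad \partial_w\Phi_\lambda=-\lambda\Phi_\lambda,\qquad |\partial_r\Phi_\lambda|\lesssim\frac{e^{-\lambda w}}r.$$

**Proof.** In Minkowski space take $\Phi_\lambda=e^{-\lambda w}(1-e^{-2\lambda r})/(2\lambda r)$, which is smooth on $\mathbb R^{1+3}$.

On Kerr, let $\Theta_\lambda$ be the ground state of $-\Delta_{\mathbb S^2}-a^2\lambda^2\sin^2\theta$, normalized to have mean one. Its eigenvalue $\Lambda$ satisfies $|\Lambda|\le a^2\lambda^2$. The function $\Theta_\lambda$ is axisymmetric and tends uniformly to $1$ as $\lambda\to0$.

Put $\mu=\Delta/\varpi^2\approx1-1/r$. By (27), $\Phi_\lambda=e^{-\lambda w}\varpi^{-1}\varphi(r)\Theta_\lambda$ is a solution if
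$$(\mu\varphi')'+2\lambda\varphi'=V\varphi,\qquad V=V_0+\Lambda\varpi^{-2},\qquad V_0=\varpi^{-1}(\mu\varpi')'.$$
Since $\mu'=2M(r^2-a^2)\varpi^{-4}$ and $\varpi''=a^2\varpi^{-3}$, we have $V_0\approx r^{-3}$ on $[1,\infty)$.

Writing $\varrho_*=r_*(\varrho)$, we solve the Volterra equation
$$\varphi(r)=1+\int_1^r\mathcal K(r,\varrho)V(\varrho)\varphi(\varrho)\,d\varrho,\qquad \mathcal K=\frac{1-e^{-2\lambda(r_*-\varrho_*)}}{2\lambda}\approx\min(r_*-\varrho_*,\lambda^{-1}).$$
With $r_\lambda=\min(r,1/\lambda)$, we have
$$\mathcal K\lesssim r_\lambda\big(1+|\log(\varrho-1)|\big),\qquad V_0(\varrho)\varrho_\lambda\lesssim\varrho^{-2},\qquad |\Lambda|\varpi(\varrho)^{-2}\varrho_\lambda\lesssim\lambda\varrho^{-2}.$$
The function $(1+|\log(\varrho-1)|)\varrho^{-2}$ is integrable on $(1,\infty)$. So iteration gives a solution with $|\varphi|\lesssim r_\lambda$, and the term containing $\Lambda$ contributes $O(\lambda r_\lambda)$.

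Integrating over $2\le\varrho\le3$ when $r\ge4$ shows that $1+\int_1^r\mathcal KV_0\gtrsim r_\lambda$ for all $r$. As long as $\varphi\ge1/2$ on $[1,r]$, we therefore have
$$\varphi(r)\ge\tfrac34+(c-C\lambda)r_\lambda.$$
For small $\lambda_0$, continuity gives $\varphi\approx r_\lambda$ on $[1,\infty)$.

Finally, $\mu\varphi'=\int_1^re^{-2\lambda(r_*-\varrho_*)}V\varphi\,d\varrho$. This verifies the differential equation, and it gives $|\varphi'|\lesssim\mu^{-1}\int_1^r\varrho^{-2}d\varrho\lesssim1$. The stated bounds follow. ∎

### The cutoff

The functions $\Phi_\lambda$ are not smooth at the future horizon. We avoid the horizon by cutting off in the outgoing Kerr–Schild time $\sigma=w+r$. (A cutoff in $w$ is used for $a=0$ in [7].)

Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. For $T\ge T_0:=1/\lambda_0$, put
$$\eta_T=\eta(\sigma/T)^{2p'}.$$
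We have $t=w+r_*+h$, where $r_*+h\le C\langle r\rangle$ and $r_*+h\to-\infty$ at the horizon. So the set $\{t\ge0,\ w\ge1,\ \sigma\le T\}$ is compact, avoids the horizon, and lies in $\{r\le T,\ t\le C_0T\}$ for a constant $C_0\ge1$.

From (27), for axisymmetric $\Phi$,
$$\Box_g\sigma=-\frac{2M}{\rho^2},\qquad g^{-1}(d\sigma,d\Phi)=-\partial_w\Phi-\frac{2Mr}{\rho^2}\partial_r\Phi.$$
In particular, $g^{-1}(d\sigma,d\sigma)$ is bounded. Lemma 6 now gives, on $\{w\ge1\}$,
$$|\Box_g(\Phi_\lambda\eta_T)|\lesssim T^{-1}r^{-1}e^{-\lambda w}\eta_T^{1/p}. \tag{28}$$

For $T_0\le T<T_\varepsilon/C_0$, Green's formula and (5) yield
$$\int|u|^p\Phi_\lambda\eta_T\,dV\lesssim\varepsilon+T^{-1}\int|u|\,\eta_T^{1/p}r^{-1}e^{-\lambda w}\,dV, \tag{29}$$
with integrals over $t\ge0$.

We check that the boundary term is $O(\varepsilon)$ uniformly in $\lambda$ and $T$. This is clear away from the horizon. Near the horizon,
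$$|\mathbf n(\Phi_\lambda\eta_T)|\lesssim1+\mu^{-1}\big(\lambda e^{-\lambda w}+T^{-1}1_{\{w\le T\}}\big),$$
and $|dw|\approx dr/\mu$ along $\{t=0\}$. So the integral of this expression is bounded.

### The superposition inequality

Define
$$J(T)=T^{-q}\int|u|^p\eta_T\,dV,\qquad Z(T)=\int_{T_0}^TJ(\tau)^p\,\frac{d\tau}\tau.$$

**Proposition 7.** *There is $C_2$, independent of $\varepsilon$ and $T$, such that*
$$Z(T)\le C_2\big(\varepsilon^p+J(T)\big)\qquad(T_0\le T<T_\varepsilon/C_0).$$

**Proof.** Let $1/T\le\lambda\le\lambda_0$. On the support of $u$ we have $\Phi_\lambda\eta_T\gtrsim\eta_{1/\lambda}$. So the left side of (29) is at least $c\lambda^{-q}J(1/\lambda)$.

Let $\beta\ge0$ be supported in $[1/T,\lambda_0]$, with $\|\beta\|_{L^{p'}(d\lambda/\lambda)}=1$, and put
$$\hat\beta(w)=\int\beta(\lambda)e^{-\lambda w}\lambda^{q-1}d\lambda.$$
Since $w^q\hat\beta(w)=\int_0^\infty\beta(\xi/w)e^{-\xi}\xi^{q-1}d\xi$, Minkowski's inequality gives
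$$\|\hat\beta\|_{L^{p'}(0,\infty)}=\|w^q\hat\beta\|_{L^{p'}(dw/w)}\lesssim1.$$
Also $\int\beta\lambda^{q-1}d\lambda\lesssim1$.

Integrate the inequality for $\lambda^{-q}J(1/\lambda)$ against $\beta(\lambda)\lambda^{q-1}d\lambda$. Hölder's inequality gives
$$\begin{aligned}
\int\beta(\lambda)J(1/\lambda)\frac{d\lambda}\lambda
&\lesssim\varepsilon+T^{-1}\big(T^qJ(T)\big)^{1/p}\Big(\int_0^Tr^{2-p'}dr\Big)^{q}\\
&\lesssim\varepsilon+T^{q/p+3q-2}J(T)^{1/p}.
\end{aligned}$$
By (1), $q/p+3q=q(p+1)=2$, so the power of $T$ vanishes. The supremum of the left side over $\beta$ is $Z(T)^{1/p}$. ∎

Suppose that $Z(T_1)\ge2C_2\varepsilon^p$ for some $T_1<T_\varepsilon/C_0$. Then, for $T_1\le T<T_\varepsilon/C_0$,
$$\frac{dZ}{d\log T}=J^p\ge\Big(\frac Z{2C_2}\Big)^p.$$
Integrating, we get
$$\log(T_\varepsilon/C_0)\le\log T_1+C_3Z(T_1)^{1-p}, \tag{30}$$
where $C_3$ depends only on $C_2$.

### Proof of the Theorem

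If $\mathcal F\equiv0$, the limit follows from (26). Assume $\mathcal F\not\equiv0$. Lemma 3 gives (4), so $s_*<\infty$.

Fix $S<s_*$, apply Proposition 5 on $[0,e^{S/\delta}]$, and set $T_1=e^{S/\delta}/C_0$. For $2^{\delta^{-1/2}+4}\le\tau\le T_1$, choose $j$ with $2^{j+3}\le\tau<2^{j+4}$. Then $D_j$ is good, and $\eta_\tau=1$ on
$$\mathcal D=\{x\in D_j,\ |t-r|\le\delta r\}.$$
By (23) and $3-p=q$,
$$\int_{\mathcal D}|U|^p\,dV\ge c\,\varepsilon^p2^{jq}\big(\bar A(\delta\log\tau)-o(1)\big),$$
with $c>0$ independent of $S$. By Hölder's inequality, (22) and Proposition 5,
$$\int_{\mathcal D}|u-U|^p\,dV\lesssim2^{jq}\|u-U\|_{X^\infty}^{p-2}\|u-U\|_X^2=o(\varepsilon^p2^{jq}).$$
Hence $J(\tau)\ge c\,\varepsilon^p(\bar A(\delta\log\tau)-o(1))$, uniformly in this range of $\tau$. Since $\varepsilon^{p^2}/\delta=\varepsilon^p$,
$$\liminf_{\varepsilon\to0}\varepsilon^{-p}Z(T_1)\ge c\int_0^S\bar A^p\,ds,$$
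again with $c$ independent of $S$.

By Lemma 3, the right side exceeds $2C_2$ when $S$ is close to $s_*$. Multiplying (30) by $\delta$ then gives
$$\limsup_{\varepsilon\to0}\delta\log T_\varepsilon\le S+C_3\Big(c\int_0^S\bar A^p\,ds\Big)^{1-p}.$$
As $S\uparrow s_*$, the last term tends to zero by Lemma 3. Together with (26), and since $p(p-1)=2+\sqrt2$, this proves
$$\lim_{\varepsilon\to0}\varepsilon^{2+\sqrt2}\log T_\varepsilon=s_*.$$

Finally, suppose that $f_0=0$ and $0\le f_1\not\equiv0$. Green's formula for $\psi$ and (28) give
$$\int_{\{t=0\}}f_1\Phi_{\lambda_0}\eta_T\lesssim\frac1T\int_{r\le T}\Big(\iint|r\psi|e^{-\lambda_0w}\,dw\,d\omega\Big)dr.$$
As $T\to\infty$, the left side tends to a positive number. The function $r\psi$ is bounded, by (L1) and (L2), so the right side tends to $\iint|\mathcal F|e^{-\lambda_0w}\,dw\,d\omega$. Thus $\mathcal F\not\equiv0$. ∎
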